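# Bounded extensions of holomorphic functions from algebraic hypersurfaces of the polydisk

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A function on an analytic variety is called holomorphic if it is locally the restriction of a holomorphic function on the ambient space. The extension theory of such functions rests on a theorem of H. Cartan (see [12]).

**Theorem 1.1.** *Every holomorphic function on an analytic variety in a domain of holomorphy is the restriction of a function holomorphic on the whole domain.*

Cartan's theorem gives no control on the size of the extension. We determine exactly when it holds with bounds for an algebraic hypersurface of the polydisk $\mathbb D^n$. Write $H^\infty(V)$ for the bounded holomorphic functions on $V$, and $\|f\|_V=\sup_V|f|$.

**Definition 1.2.** A variety $V\subseteq\mathbb D^n$ has the *bounded extension property* if every $f\in H^\infty(V)$ is the restriction of a function in $H^\infty(\mathbb D^n)$.

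Agler and McCarthy [3], motivated by Pick interpolation and Andô's inequality, asked when the extension can be made with no increase in norm. They showed that among relatively polynomially convex subsets of $\mathbb D^2$ only the retracts allow this. For algebraic subsets of $\mathbb D^3$, Kosiński and McCarthy [15] found exactly one further example, up to automorphism.

If the norm may grow, many more varieties qualify, and the problem of describing them goes back to Rudin [16, §7.5] and Alexander [4]. Positive results were obtained by Alexander, by Andreotti and Stoll [6], and, for embedded disks, by Stout [17]. Henkin and Polyakov [13] treated varieties that satisfy a transversality condition at the boundary (see also [1]). Knese [14] treated distinguished varieties with no singularities on the torus. A short survey is in [2]. Rudin also asked whether bounded extension can always be carried out by a linear operator.

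We solve both problems for all algebraic hypersurfaces, in every dimension, with no assumption of smoothness or transversality. Varieties of higher codimension and nonalgebraic varieties are not treated here.

The answer is simplest when $\mathbb D$ is replaced by the upper half-plane $\mathbb H$, through $\lambda=(1+iz)/(1-iz)$. Throughout, $p$ is a square-free polynomial of degree $d$, and
$$V=\{z\in\mathbb H^n: p(z)=0\}$$
is nonempty. Vectors are multiplied and divided coordinatewise. We put $t^v=(t^{v_1},\dots,t^{v_n})$, let $1_J$ be the indicator vector of $J\subseteq\{1,\dots,n\}$, and write $z_J=1_Jz$ and $\partial_\xi=\sum\xi_j\partial_j$.

**Definition 1.3.** A nonzero polynomial $q$ is a *limit* of $p$ if $c_k\,p(x_k+r_kz)\to q(z)$ coefficientwise for some $c_k\in\mathbb C$, $x_k\in\mathbb R^n$ and $r_k\in(0,\infty)^n$.

**Definition 1.4.** A polynomial $q$ is *multiple* if it has a repeated factor that vanishes somewhere in $\mathbb H^n$. It is a *saddle* if there is a vector $v\in\mathbb R^n$, with support $J$, such that

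1. $q(t^vz)=q(z)$ for all $t>0$;
2. $q(z+t1_J)=q(z)$ for all $t$;
3. $q$ depends on $z_J$, and does not vanish identically on $\{z_J=0\}$.

The model saddle, with $v=(1,1,-1,-1)$, is
$$(z_1-z_2)(z_3-z_4)-1.\tag{1.5}$$
Our main result says that these two kinds of limit are the only obstructions.

**Theorem 1.6.** *The following are equivalent.*

(a) *$V$ has the bounded extension property.*

(b) *There is a bounded linear extension operator $H^\infty(V)\to H^\infty(\mathbb H^n)$.*

(c) *There is a constant $C$ such that, for every polynomial $f$ in the disk coordinates $\lambda$, the function $f|_V$ has an extension of norm at most $C\|f\|_V$.*

(d) *No limit of $p$ is multiple, and no limit of $p$ is a saddle.*

The operator in (b), applied entrywise, extends matrix-valued functions with the same bound. Condition (d) is a first-order statement about the coefficients of $p$, since condition 1 of Definition 1.4 reads $\sum v_jz_j\partial_jq=0$. By the Tarski–Seidenberg theorem, the bounded extension property is therefore decided, in each degree, by finitely many polynomial equations and inequalities.

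A multiple limit can be detected on hyperbolic balls of fixed size, but a saddle is a global obstruction. To make this precise, let
$$B_t(\zeta)=\{z:|z_j-\zeta_j|<t\operatorname{Im}\zeta_j\text{ for all }j\},\qquad B(\zeta)=B_{1/2}(\zeta),$$
and for $f$ holomorphic on $V$ put
$$\|f\|_{\rm loc}=\sup_{\zeta\in\mathbb H^n}\ \inf\{\|G\|_{B(\zeta)}:G\in H^\infty(B(\zeta)),\ G=f\text{ on }V\cap B(\zeta)\}.\tag{1.7}$$
Clearly $\|f\|_V\le\|f\|_{\rm loc}$, and $\|f\|_{\rm loc}$ is finite if $f$ has a bounded extension. For singular hypersurfaces in strictly pseudoconvex domains, Alexandre and Mazzilli [5] build bounded extensions from local ones of this kind. On the polydisk the situation is as follows.

**Theorem 1.8.** *Every $f$ with $\|f\|_{\rm loc}<\infty$ has a bounded extension to $\mathbb H^n$ if and only if no limit of $p$ is a saddle. In that case there is a linear extension operator $\mathcal E$ with $\|\mathcal Ef\|_{\mathbb H^n}\le C\|f\|_{\rm loc}$.*

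Let $q$ be a saddle, and split $J$ into the *blocks* on which $v$ is constant. The space $\{\xi:\partial_\xi q=0\}$ contains $1_J$ and is invariant under $t^v$. Hence it contains $1_A$ for every block $A$. In particular $q$ does not depend on a variable that is alone in its block. Each monomial $z^\alpha$ of $q$ has $\alpha\cdot v=0$, so if it involves one block it involves two. A saddle thus needs at least four variables.

**Corollary 1.9.** *Let $n\le3$. A holomorphic function on $V$ has a bounded extension if and only if $\|f\|_{\rm loc}<\infty$. The variety $V$ has the bounded extension property if and only if no limit of $p$ is multiple.*

For example, if $p$ has degree at most one in each variable, then so do its limits, and none is multiple. All such hypersurfaces of $\mathbb D^3$ have the bounded extension property. In four variables the smooth quadric (1.5) shows that both assertions of the corollary fail. The graph
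$$\lambda_5=1+(\lambda_1-\lambda_2)(\lambda_3-\lambda_4)$$
in $\mathbb D^5$ also lacks the property, since it has the limit $2iz_5+4(z_1-z_2)(z_3-z_4)$.

On the other hand, translation invariance forces every saddle to have zeros in $(-\mathbb H)^n$. If $p$ has no zeros there, then by Hurwitz's theorem neither do its limits. So Corollary 1.9 holds in every dimension for zero sets of rational inner functions.

The necessity of the conditions is proved in Section 2. The test function used there combines many frequency rectangles of different shapes, in the spirit of Carleson's bidisk counterexample [9]. Sufficiency takes three steps. Section 3 covers $\mathbb H^n$ by boxes, which may reach the boundary, on which extension is easy. Section 4 attaches a holomorphic weight to each box, so that the weights are summable. Section 5 glues the local extensions by a weighted Cauchy formula. The use of weights in extension formulas follows Berndtsson [7], though the formula needed here is different.

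We use the following conventions. The norm $\|q\|$ of a polynomial is the Euclidean norm of its coefficients. For $\omega=c+i\tau$ in the closure $\overline{\mathbb H}^n\subset\mathbb C^n$, put
$$q^\omega(w)=q(c+\tau w).$$
A limit of a limit of $p$ is a limit of $p$. In particular, if $q$ is a limit, then $q^\omega$ is a limit or is zero. Since $p$ is square-free, it divides every holomorphic function on an open subset of $\mathbb H^n$ that vanishes on $V$. We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $p$ and on choices that have been fixed, and $X\asymp Y$ if $X\lesssim Y\lesssim X$.

## 2. Multiple limits and saddles obstruct extension

This section proves the necessity in Theorems 1.6 and 1.8. We begin with a division estimate.

**Lemma 2.1.** *Let $0<t<1$. If $\deg q\le d$, $\zeta\in\mathbb H^n$, and $h$ is holomorphic on $B_t(\zeta)$, then*
$$\|q^\zeta\|\,|h(\zeta)|\le C(n,d,t)\sup_{B_t(\zeta)}|qh|.$$

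*Proof.* We may assume that $\zeta=(i,\dots,i)$ and $\|q\|=1$. Each such $q$ is bounded away from zero on some small circle about $\zeta$ in a complex line, and so are all nearby polynomials. Now use the maximum principle and the compactness of the unit sphere. ∎

Let $\mathcal A$ consist of the functions that are holomorphic on $\mathbb H^n$, continuous on $\overline{\mathbb H}^n$, and tend to $0$ as $|z|\to\infty$. In disk coordinates they belong to the polydisk algebra.

If $p_k(z)=c_kp(x_k+r_kz)\to q$, let $V_k$ be the zero set of $p_k$ in $\mathbb H^n$. The maps $z\mapsto x_k+r_kz$ preserve $\mathcal A$ and the family of balls $B(\zeta)$. So the hypotheses of the next two propositions pass to each $V_k$ with the same constant.

**Proposition 2.2.** *Suppose every $F\in\mathcal A$ agrees on $V$ with a function in $H^\infty(\mathbb H^n)$ of norm at most $C\|F\|_V$. Then no limit of $p$ is multiple.*

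*Proof.* Let $p_k\to q=q_1^2q_2$, and put $F=q_1q_2\prod_j(z_j+i)^{-d-1}$. This function lies in $\mathcal A$ and vanishes at the zeros of $q$ in $\overline{\mathbb H}^n$, so $\|F\|_{V_k}\to0$. Hence $F=G_k+p_kh_k$, where $G_k\to0$ uniformly and $h_k$ is holomorphic. By Lemma 2.1 the $h_k$ are locally uniformly bounded. So $F/q$ is holomorphic on $\mathbb H^n$, and $q_1$ has no zeros there. ∎

**Proposition 2.3.** *Suppose every $F\in\mathcal A$ agrees on $V$ with a function in $H^\infty(\mathbb H^n)$ of norm at most $C\|F|_V\|_{\rm loc}$. Then no limit of $p$ is a saddle.*

*Proof.* Suppose $p_k\to q$, where $q$ is a saddle. Let $A_1,\dots,A_b$ be its blocks, and let $\nu_m$ be the value of $v$ on $A_m$. Write $z=(u,s)$, where $u$ collects the coordinates in $J$. Put $q_0(s)=q(0,s)$ and $D(s)=\prod_j(s_j+i)^d$. For $u\in\mathbb H^J$ define
$$\delta_m=\max_{j,l\in A_m}|u_j-\bar u_l|,\qquad R_\pm=\max_{\pm\nu_m>0}\delta_m^{1/|\nu_m|},\qquad R=R_+R_-.$$
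On each $B(\zeta)$ these quantities vary by at most a fixed factor.

After real translations along the blocks, which do not change $q$, we have $|u_j|\le\delta_m$ for $j\in A_m$. If $\alpha\ne0$ and $\alpha\cdot v=0$, this gives $|u^\alpha|\le R^e$, where $e=\sum_{v_j>0}\alpha_jv_j>0$. So for some $e_0>0$,
$$|q-q_0|\lesssim R^{e_0}|D|\quad\text{when }R\lesssim1.\tag{2.4}$$

*The test function.* Let $\sigma_m$ be a probability measure with smooth, compactly supported density on the open simplex $\{\xi\in(0,\infty)^{A_m}:\sum\xi_j=1\}$. (It is a point mass if $|A_m|=1$.) Put
$$g(u)=\prod_{m=1}^b\int e^{i\xi\cdot u}\,d\sigma_m(\xi).$$
The $m$th factor is bounded by $1$ and decays exponentially in $\max_{A_m}\operatorname{Im}u_j$. An integration by parts bounds it by $C/|u_j-u_l|$ for $j,l\in A_m$. Thus $|g|\lesssim(1+\delta_m)^{-1}$ for every $m$.

For $0<\varepsilon<1/2$ and $L\ge1$, set
$$g_l(u)=g(\varepsilon2^{lv}u),\qquad h=D^{-1}\sum_{l=1}^Lg_l,\qquad F=q_0h.$$
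If the maxima defining $R_\pm$ are attained at blocks with values $\nu>0>\nu'$, then
$$|g_l|\lesssim\min\{1,\ \varepsilon^{-1}(2^lR_+)^{-\nu},\ \varepsilon^{-1}(2^{-l}R_-)^{-|\nu'|}\}.$$
Summing over $l$ gives, uniformly in $L$,
$$|Dh|\lesssim\log(1/\varepsilon)+\log^+(1/R).\tag{2.5}$$
If $R(\zeta)\ge1$, then $|F|\lesssim\log(1/\varepsilon)$ on $B(\zeta)$. If $R(\zeta)<1$, then by (2.4) and (2.5) the same bound holds for $F-qh=(q_0-q)h$.

For $t>0$ the function $F_t=F\prod_j(1-itz_j)^{-1}$ lies in $\mathcal A$. It is bounded by $1$ on $B(\zeta)$ when $|\zeta|$ is large. The remaining balls lie in a bounded set, on which $(p_k-q)h\to0$ uniformly. Also $F-p_kh=F$ on $V_k$. So for large $k$ the local norm of $F_t$ on $V_k$ is $\lesssim\log(1/\varepsilon)$.

Apply the hypothesis, and let $k\to\infty$ and then $t\to0$ along subsequences. By Hurwitz's theorem, each point of $Z=\{q=0\}\cap\mathbb H^n$ is a limit of points of $V_k$. We obtain a holomorphic function $G$ with
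$$G=F\text{ on }Z,\qquad |G|\le K:=C\log(1/\varepsilon),\tag{2.6}$$
where $C$ is independent of $\varepsilon$ and $L$.

*The contradiction.* For $t\in\mathbb R^b$ let $t^*=\sum t_m1_{A_m}$. Then $g_l(u+t^*)=\chi_l(t)g_l(u)$, where the characters $\chi_l(t)=\exp(i\varepsilon\sum_m2^{l\nu_m}t_m)$ are distinct. Average $G(z+t^*)\overline{\chi_l(t)}$ over expanding cubes, and pass to a subsequence along which the averages converge locally uniformly for $l=1,\dots,L$. Since $Z$ is invariant under these translations, the limits $G_l$ satisfy
$$G_l(z+t^*)=\chi_l(t)G_l(z),\qquad G_l=q_0g_l/D\ \text{ on }Z,\qquad\sum_{l=1}^L|G_l|^2\le K^2.\tag{2.7}$$
The last relation is Bessel's inequality. The first persists for complex $t$ as long as $z+t^*\in\mathbb H^n$.

Fix $s$, with coordinates in $\mathbb H$, such that $\gamma=q_0(s)/D(s)\neq0$ and $q(\cdot,s)$ is not constant. Fix $u_0\in\mathbb C^J$ with $q(u_0,s)=0$. The function
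$$H_l(u)=G_l(\varepsilon^{-1}2^{-lv}u,s)$$
is bounded by $K$ on $\mathbb H^J$. For small $\varepsilon$, the symmetries of $q$ show that $u=i1_J+\varepsilon u_0$ corresponds to a point of $Z$. So $H_l=\gamma g$ at that point. As $g(i1_J)=e^{-b}$, Cauchy's estimates give
$$|H_l(i1_J)-\gamma e^{-b}|\lesssim\varepsilon\log(1/\varepsilon).$$
Fix $\varepsilon$, independently of $L$, so small that $|H_l(i1_J)|\ge|\gamma|e^{-b}/2$.

By the first identity in (2.7), $G_l(iy1_J,s)\to e^bH_l(i1_J)$ as $y\downarrow0$. Hence $L|\gamma|^2/4\le K^2$ for every $L$, which is impossible. ∎

## 3. Boxes adapted to a polynomial without saddles

From now until the last paragraphs of Section 5, we assume that no limit of $p$ is a saddle.

We may also assume that $p$ depends on every variable. Indeed, if $z_j$ is missing, replace $p$ by $(z_j+i)p$, which leaves $V$ unchanged. The new limits have the form $\ell(z_j)q$, where $\deg\ell\le1$ and $q$ is an old limit. If $\ell q$ is multiple, so is $q$. If $\ell q$ is a saddle, so is $q$, because translation invariance forces $\ell$ to be constant when $j\in J$.

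We shall use these standard facts from [8] and [10].

- Sets defined by first-order formulas from semialgebraic data are semialgebraic.
- A semialgebraic family of nonempty sets has a semialgebraic choice function.
- The members of a semialgebraic family have boundedly many components.
- As $t\downarrow0$, a semialgebraic function of $t$ is either eventually zero or asymptotic to $ct^e$ with $c\neq0$.

Let $\mathcal L$ be the set of limits of $p$ of norm one. It is compact and semialgebraic.

Say that $q$ is *$v$-invariant about $c$* if $q(c+t^vw)=q(c+w)$ for all $t>0$. This means that $\alpha\cdot v=0$ for every monomial $w^\alpha$ of $q(c+w)$. In degree at most $d$ there are only finitely many sets of monomials. So we can fix a finite set $\mathcal V\subset\mathbb R^n\setminus\{0\}$ such that invariance for some $v\ne0$ implies invariance for an element of $\mathcal V$ with the same support.

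**Definition 3.1.** A point $\omega=c+i\tau\in\overline{\mathbb H}^n$ is a *center* of $q$ if, for some $v\neq0$ with support $J$, the polynomial $q$ is $v$-invariant about $c$, satisfies $\partial_{\tau_J}q=0$, and does not vanish identically on $\{w_J=c_J\}$. A pair $(q,\omega)\in\mathcal L\times\overline{\mathbb H}^n$ is *regular* if $q^\omega\ne0$ and $\omega$ is not a center of $q$.

The absence of saddles is used only through the next lemma.

**Lemma 3.2.** *If $q$ is a limit of $p$ and $\omega$ is a center of $q$, then, with $J$ as above,*
$$q(c+\tau w_J+w_{J^c})=q(c+w_{J^c})\quad\text{for all }w.\tag{3.3}$$
*The regular pairs form an open semialgebraic subset of $\mathcal L\times\overline{\mathbb H}^n$.*

*Proof.* The left side of (3.3) does not vanish identically on $\{w_J=0\}$, so it is a limit of $p$. It satisfies conditions 1 and 2 of Definition 1.4. As it is not a saddle, it is independent of $w_J$.

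Suppose irregular pairs $(q_k,\omega_k)$ converge to $(q,\omega)$, and $q^\omega\neq0$. Along a subsequence, $\omega_k$ is a center of $q_k$ for one fixed $v\in\mathcal V$. The two invariance conditions and (3.3) pass to the limit. By (3.3) and $q^\omega\ne0$, the polynomial $q$ does not vanish identically on $\{w_J=c_J\}$. So $\omega$ is a center of $q$. ∎

**Proposition 3.4.** *There are $\eta_0>0$ and a semialgebraic map $r:\mathbb H^n\to(0,\infty)^n$, with $r(a)\ge\operatorname{Im}a$, having the following property. Put*
$$P_a(w)=p(\operatorname{Re}a+r(a)w)/M_a,\qquad\omega_a=i\operatorname{Im}a/r(a),$$
*where $M_a>0$ is chosen so that $\|P_a\|=1$. Then every $(P_a,\omega_a)$ is at distance at least $\eta_0$ from all irregular pairs.*

*Proof.* By semialgebraic choice, it suffices to find an $\eta_0$ for which every $a$ admits a suitable $r$. Suppose there is none. Then there is a semialgebraic curve $a(t)$, $0<t<1$, such that every $r\ge\operatorname{Im}a(t)$ gives a pair within distance $t$ of an irregular pair.

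The coefficients of $p^{a(t)}/\|p^{a(t)}\|$ that are not eventually zero are asymptotic to $\gamma_\alpha t^{e_\alpha}$, with $\gamma_\alpha\ne0$ and $\min e_\alpha=0$. Only these indices $\alpha$ are considered below. The polytope
$$\Pi=\{\rho\in[0,\infty)^n:\alpha\cdot\rho\le e_\alpha\text{ for all }\alpha\}$$
contains $0$. It is compact because $p$ depends on every variable.

For $\rho\in\Pi$ take $r=t^{-\rho}\operatorname{Im}a(t)$. As $t\to0$, the resulting pairs tend to $(q_\rho/\|q_\rho\|,\omega_\rho)$, where
$$q_\rho=\sum_{\alpha\cdot\rho=e_\alpha}\gamma_\alpha w^\alpha,\qquad\omega_\rho=i1_{\{j:\rho_j=0\}}.$$
By Lemma 3.2 this pair is irregular. Call $w^\alpha$ *basic* if $e_\alpha=0$. A basic monomial occurs in every $q_\rho$ and involves only variables with $\rho_j=0$. Hence $(q_\rho)^{\omega_\rho}\neq0$, and $\omega_\rho$ must be a center of $q_\rho$.

Let $\rho^1,\dots,\rho^m$ be the vertices of $\Pi$. Let $v^k$, with support $J_k$, exhibit $\omega_{\rho^k}$ as a center of $q_{\rho^k}$, and put
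$$I_k=\{j\in J_k:\rho_j^k=0\}.$$
This set is nonempty, for otherwise $\rho^k\pm hv^k\in\Pi$ for small $h$. Basic monomials involve no variable of $J_k\setminus I_k$. By (3.3), they therefore involve no variable of $J_k$.

Define concave functions $g_k(\rho)=\min_{j\in I_k}\rho_j$. For $\beta$ in the standard simplex $\Delta\subset\mathbb R^m$, let $\rho(\beta)=\sum\beta_k\rho^k$. Ky Fan's inequality [11] says that if $\phi$ is continuous on $\Delta\times\Delta$, concave in its second argument, and zero on the diagonal, then $\phi(\beta,\cdot)\le0$ for some $\beta$. Apply it to
$$\phi(\beta,\beta')=\sum_k\beta_k\big[g_k(\rho(\beta'))-g_k(\rho(\beta))\big].$$
We obtain $\beta$ such that
$$\rho=\rho(\beta)\ \text{ maximizes }\ \sum_k\beta_kg_k\ \text{ on }\Pi.\tag{3.5}$$

From now on consider only those $k$ with $\beta_k>0$. Every monomial of $q_\rho$ occurs in $q_{\rho^k}$. So $q_\rho$ is $v^k$-invariant about $0$, and
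$$q_\rho(w)=\lim_{t\to0}q_{\rho^k}(t^{\rho^k-\rho}w).$$
The polynomial under the limit sign is constant in the direction $t^\rho1_{I_k}$. Dividing this vector by $t^{g_k(\rho)}$ and letting $t\to0$, we see that $q_\rho$ is constant in the direction $1_{I_k'}$, where
$$I_k'=\{j\in I_k:\rho_j=g_k(\rho)\}.$$

Put $I=\bigcup I_k'$ and $J=\bigcup J_k$. A generic linear combination of the $v^k$ has support $J$. The basic monomials show that $q_\rho$ does not vanish identically on $\{w_J=0\}$. Thus $i\sum_k1_{I_k'}$ is a center of $q_\rho$. By (3.3), every monomial of $q_\rho$ that involves a variable of $I$ also involves a variable of $J\setminus I$.

Moreover $\rho_j>0$ for $j\in J\setminus I$. Indeed, for some $k$ either $j\in J_k\setminus I_k$, so that $\rho_j^k>0$, or $j\in I_k\setminus I_k'$, so that $\rho_j>g_k(\rho)\ge0$. It follows that
$$\rho+h\,(1_I-d\,1_{J\setminus I})\in\Pi$$
for small $h>0$. This move increases each $g_k$ by $h$, contradicting (3.5). ∎

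For $a\in\mathbb H^n$ and $t>0$, define the box
$$Q_a(t)=\{z\in\mathbb H^n:|\operatorname{Re}(z_j-a_j)|,\ |\operatorname{Im}(z_j-a_j)|<t\,r_j(a)\text{ for all }j\}.$$
Its natural coordinate is $w=w_a(z)=(z-\operatorname{Re}a)/r(a)$. Note that $\operatorname{Im}z\le2r(a)$ on $Q_a(1)$. Put $M(z)=\|p^z\|$, so that $M(z)=M_a\|(P_a)^w\|$.

**Lemma 3.6.** *There is an $\eta\in(0,1)$, with $\sqrt{2n}\,\eta<\eta_0$, such that the following hold uniformly in $a$.*

(i) *$M(z)\asymp M_a$ on $Q_a(\eta)$.*

(ii) *Each holomorphic $f$ on $V$ agrees on $V\cap Q_a(\eta)$ with a holomorphic function $F_a$ on $Q_a(\eta)$ that depends linearly on $f$ and satisfies $|F_a|\lesssim\|f\|_{\rm loc}$.*

(iii) *If no limit of $p$ is multiple, one can arrange that $|F_a|\lesssim\|f\|_V$.*

*Proof.* We work in the coordinate $w$. The closure of the set of pairs $(P_a,\omega_a)$ is compact and consists of regular pairs. So it suffices to fix one pair $(q,\omega)$ in this closure, and to treat $(P,\omega_a)=(P_a,\omega_a)$ near $(q,\omega)$ and $w\in\mathbb H^n$ near $\omega$. Since $q^\omega\ne0$, (i) follows by continuity.

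If $q(\omega)\neq0$, take $F_a=0$. Otherwise write $\omega=i\tau$ and $T=\{j:\tau_j>0\}$. The polynomial $q(w_T)$ is not zero. Choose a small vector $\xi$, supported in $T$, with $|\xi_j|<\tau_j/4$ on $T$ and $q(\omega+t\xi)\ne0$ for $|t|=1$. Then $|P(w+t\xi)|\gtrsim1$ for $|t|=1$ and $(P,w)$ near $(q,\omega)$. Let $G$ be an extension of $f$ given by Theorem 1.1, and put
$$F_a(w)=G(w)-\frac{P(w)}{2\pi i}\oint_{|t|=1}\frac{G(w+t\xi)}{t\,P(w+t\xi)}\,dt.\tag{3.7}$$
This function is holomorphic and equals $f$ on $V$. The right side vanishes when $G$ is a multiple of $P$ near the disk $\{w+t\xi:|t|\le1\}$, and this disk lies in $B(w)$. So $F_a(w)$ may be computed from any extension of $f$ to $B(w)$. This proves (ii).

For (iii), note that $q(w_T)$ is a limit of $p$. It therefore factors as $q_1q_2$, with $q_1$ square-free and $q_2$ zero-free on $\mathbb H^n$. Choose $\xi$ above so that the top-degree form of $q_1$ does not vanish at $\xi$. Then the discriminant of $t\mapsto q_1(w+t\xi)$ is a nonzero polynomial in $w_T$. Choose a small $\xi'$, supported in $T$, so that this discriminant has no zero on the circle $\omega+\sigma\xi'$, $|\sigma|=1$. For $(P,w)$ in a smaller neighborhood of $(q,\omega)$, we then have
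$$|P|+|\partial_\xi P|\gtrsim1\quad\text{at }w+\sigma\xi'+t\xi,\qquad|\sigma|=1,\ |t|\le1.$$
If $w'=w+\sigma\xi'$ is not in $V$, the residue theorem turns (3.7) into
$$F_a(w')=-\sum_{|t|<1,\ P(w'+t\xi)=0}\frac{P(w')}{t}\cdot\frac{f(w'+t\xi)}{\partial_\xi P(w'+t\xi)}.$$
There are at most $d$ terms, and $|P(w')|\lesssim|t|$ in each. Hence $|F_a(w')|\lesssim\|f\|_V$, which also holds if $w'\in V$. The maximum principle in $\sigma$ gives the same bound at $w$. ∎

## 4. The boxes carry summable weights

A single point can be close, on their own scales, to boxes of arbitrarily many shapes. We now construct weights that suppress all but a summable part of the contribution of these boxes. Fix $\epsilon=1/(2nd)$.

**Proposition 4.1.** *There are a countable set $\Gamma\subset\mathbb H^n$ and functions $k_a\in H^\infty(\mathbb H^n)$, $a\in\Gamma$, with the following properties.*

(i) *The boxes $Q_a(\eta/4)$ cover $\mathbb H^n$.*

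(ii) *$|k_a|\gtrsim1$ on $Q_a(3\eta/4)$.*

(iii) *The functions $K_a(z)=M_a^{-\epsilon}\big(1+M(z)/M_a\big)|k_a(z)|$ satisfy $\sum_aK_a(z)\lesssim|p(z)|^{-\epsilon}$.*

(iv) *Every point has a neighborhood that meets at most $C$ of the boxes $Q_a(\eta/2)$.*

We first build a factor that vanishes at the real points about which a given polynomial is dilation invariant. Fix $q\in\mathcal L$, $\tau\in[0,1]^n$, and $v\in\mathcal V$ with support $J$. For $c\in\mathbb R^n$ consider the polynomials
$$E(c)=\sum_jv_j(w_j-c_j)\partial_jq,\qquad E_0(c)=E(c)-E(0)=-\partial_{vc}q.$$
Thus $E(c)=0$ exactly when $q$ is $v$-invariant about $c$. Put
$$X=[-\eta,\eta]^n,\qquad Y=\{y\in[0,\infty)^n:|y_j-\tau_j|\le\eta\text{ for all }j\},$$
and define $X'$ and $Y'$ in the same way with $3\eta/4$ in place of $\eta$.

Regard the polynomials as a real Euclidean space with inner product $(\cdot,\cdot)$. Let $\pi_1$ and $\pi_2$ be the points of least norm in the compact convex sets $E(X)$ and $E_0(Y)$. They depend continuously and semialgebraically on $(q,\tau)$. The affine functions $\ell_m(c)=(E(c),\pi_m)$ have real coefficients and depend only on $c_J$. Extend them to complex affine functions on $\mathbb C^n$. Then
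$$\ell_1\ge\|\pi_1\|^2\text{ on }X,\qquad\operatorname{Im}\ell_2(w)\ge\|\pi_2\|^2\text{ when }\operatorname{Im}w\in Y.$$

We define two factors $\kappa^1$ and $\kappa^2$, setting $\kappa^m=1$ if $\pi_m=0$.

If $\pi_1\ne0$, let $\kappa^1=\ell_1/\ell_1(0)$. This function is positive on $X$, so the moduli of its linear coefficients sum to at most $1/\eta$. Hence $\operatorname{Re}\kappa^1(w)\ge1/4$ when $\operatorname{Re}w\in X'$.

If $\pi_2\neq0$, let $\sigma\ge\|\pi_2\|^2$ be the minimum of $\operatorname{Im}\ell_2(w)$ over $\operatorname{Im}w\in Y'$. Write $\ell_2=\ell^++\ell^-$, where $\ell^-$ collects the linear terms with negative coefficients, and let
$$\kappa^2=\frac{\ell_2}{\ell^++i\sigma}.$$
Raising one coordinate of the minimizing point by $\eta/4$ keeps it in $Y$. So the coefficients of $\ell^-$ have modulus at most $4\sigma/\eta$. Since $\operatorname{Im}\ell^+\ge0$ on $\mathbb H^n$, the function $\kappa^2$ is holomorphic there and $|\kappa^2|\lesssim1+|w|$. On $X'+iY'$ we have $|\ell_2|\ge\sigma$ and $|\ell^++i\sigma|\le|\ell_2|+C\sigma$, so $|\kappa^2|\gtrsim1$.

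Now take $(q,i\tau)=(P_a,\omega_a)$, and let $\kappa_a$ be the product of $\kappa^1\kappa^2$ over all $v\in\mathcal V$. Write $\langle w\rangle=\prod_j|w_j+i|$. The function $\kappa_a(w)$ is semialgebraic in $(a,w)$, and
$$|\kappa_a(w)|\lesssim\langle w\rangle^{2|\mathcal V|}\ \text{ on }\mathbb H^n,\qquad|\kappa_a(w_a(z))|\gtrsim1\ \text{ on }Q_a(3\eta/4).\tag{4.2}$$

**Lemma 4.3.** *Suppose that $(P_{a_k},\omega_{a_k})\to(q,i\tau)$, and that points $w_k\in\mathbb H^n$ tend to $w^*$, with $q(w^*)\ne0$. Suppose that $q$ is $v$-invariant about $c=\operatorname{Re}w^*$ for some $v\neq0$, and that $w^*$ is real on the support $J$ of $v$. Then $\kappa_{a_k}(w_k)\to0$.*

*Proof.* We may take $v\in\mathcal V$. Form $\pi_m$ and $\ell_m$ for $q,\tau,v$. Since $E(c)=0$, both $\ell_m$ vanish at $w^*$. If some $\pi_m\ne0$, the corresponding factor of $\kappa_{a_k}(w_k)$ has numerator tending to $0$ and denominator bounded away from $0$. The other factors are bounded, so the conclusion follows.

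Suppose instead that $\pi_1=\pi_2=0$. Then $E(c')=0$ and $E_0(\tau')=0$ for some $c'\in X$ and $\tau'\in Y$. Hence $v(c'-c)$ and $v\tau'$ lie in
$$\{\xi\in\mathbb R^n:\xi=\xi_J,\ \partial_\xi q=0\}.$$
This space is invariant under $t^v$, and hence under multiplication by $v$, which is injective on it and so bijective. It therefore contains $(c'-c)_J$ and $\tau'_J$.

Since $q(w^*)\ne0$, translation by $(c'-c)_J$ shows that $q$ does not vanish identically on $\{w_J=c'_J\}$. So $c'+i\tau'$ is a center of $q$ within $\sqrt{2n}\,\eta<\eta_0$ of $i\tau$. This contradicts Proposition 3.4. ∎

Let $N=d+2|\mathcal V|+1$. With $w=w_a(z)$, define
$$\Omega(z,a)=|P_a(w)\kappa_a(w)|\,\langle w\rangle^{-N}.$$
This function is semialgebraic, and $\Omega\lesssim\langle w\rangle^{-1}$. Call $m\in\mathbb Z^n$ the *shape* of $a$ if $2^{m_j}\le r_j(a)<2^{m_j+1}$ for all $j$.

**Lemma 4.4.** *For $z\in\mathbb H^n$ and $0<s\le1/2$, the points $a$ with $\Omega(z,a)\ge s$ have at most $C\log^n(1/s)$ different shapes.*

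*Proof.* The sets $R_j(z,s)=\{r_j(a):\Omega(z,a)\ge s\}$ form a semialgebraic family, so each is a union of boundedly many intervals. Let $\Lambda(s)\ge1$ be the supremum of $t'/t$ over all $z$, all $j$, and all intervals $[t,t']\subseteq R_j(z,s)$. If $\Lambda(s)$ is always finite, then $\Lambda$ is a nonincreasing semialgebraic function. So $\Lambda(s)\le s^{-C}$ for $s\le1/2$, and the lemma follows.

Suppose that $\Lambda(s)=\infty$, and let $L$ be a large integer. There are points $z_k$ and $a_k^1,\dots,a_k^L$ with $\Omega(z_k,a_k^l)\ge s$, such that the vectors $r_k^l=r(a_k^l)$ satisfy
$$|\log r_k^l-\log r_k^{l'}|\to\infty\qquad(l\neq l').$$
The points $w_k^l=w_{a_k^l}(z_k)$ are bounded. Pass to a subsequence along which $w_k^l\to w^l$, $P_{a_k^l}\to q^l$, and $\omega_{a_k^l}$ converges. Because $\Omega\ge s$, we have $q^l(w^l)\ne0$, and $\kappa_{a_k^l}(w_k^l)$ stays away from zero. As polynomials in $u$,
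$$\frac{p(z_k+r_k^lu)}{p(z_k)}\longrightarrow\frac{q^l(w^l+u)}{q^l(w^l)}.\tag{4.5}$$

If $L$ is large enough, there are $l\ne l'$ for which the right sides of (4.5) have the same monomials, and for which $w^l$ and $w^{l'}$ are real in the same coordinates. Let $v$ be a subsequential limit of the unit vectors in the direction of $\log r_k^l-\log r_k^{l'}$. For each common monomial $u^\alpha$, (4.5) shows that $(r_k^l/r_k^{l'})^\alpha$ has a finite nonzero limit. Hence $\alpha\cdot v=0$.

If $v_j\ne0$, the $j$th coordinate of $r_k^l/r_k^{l'}$ tends to $0$ or $\infty$. Since
$$r_k^l\operatorname{Im}w_k^l=\operatorname{Im}z_k=r_k^{l'}\operatorname{Im}w_k^{l'},$$
the $j$th coordinate of one of $w^l$ and $w^{l'}$ is real, and therefore this is true of both. So $w^l$ is real on the support of $v$, and $q^l$ is $v$-invariant about $\operatorname{Re}w^l$. This contradicts Lemma 4.3. ∎

*Proof of Proposition 4.1.* Among the points of shape $m$, choose a maximal set $\Gamma_m$ that is $\eta/4$-separated in the norm $\max_j2^{-m_j}|z_j|$. Let $\Gamma=\bigcup_m\Gamma_m$. Maximality gives (i). Define
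$$k_a(z)=\kappa_a(w)\prod_j(w_j+i)^{-2N-2},\qquad w=w_a(z).$$
By (4.2), $k_a$ is bounded and (ii) holds.

We have $|p(z)|=M_a|P_a(w)|$ and $M(z)\lesssim M_a\langle w\rangle^d$. Therefore
$$|p(z)|^\epsilon K_a(z)\lesssim\Omega(z,a)^\epsilon\langle w\rangle^{-2}.$$
The points $2^{-m}a$, $a\in\Gamma_m$, are separated and have imaginary parts in $(0,2)^n$. Hence $\sum_{a\in\Gamma_m}\langle w_a(z)\rangle^{-2}\lesssim1$ for each $m$. Group the $a\in\Gamma$ by the dyadic size of the bounded quantity $\Omega(z,a)$. Lemma 4.4 gives
$$\sum_{a\in\Gamma}\Omega(z,a)^\epsilon\langle w_a(z)\rangle^{-2}\lesssim\sum_{l\ge1}2^{-l\epsilon}l^n<\infty,$$
which is (iii).

For (iv), let $U=B_{\eta/32}(\zeta)$. By Lemma 2.1 with $h=1$, there is a $z\in U$ with $|p(z)|\gtrsim M(\zeta)$. If $U$ meets $Q_a(\eta/2)$, then $\operatorname{Im}\zeta\le4r(a)$, so $U\subseteq Q_a(3\eta/4)$. By (ii) and Lemma 3.6(i), $|p(z)|^\epsilon K_a(z)\gtrsim1$ for each such $a$. By (iii) there are boundedly many of them. ∎

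## 5. Which functions extend?

We now glue the local extensions of Lemma 3.6. Overlapping boxes may have very different shapes, so each term of the formula must carry the weights of all the boxes whose cutoffs are differentiated in it.

**Proposition 5.1.** *Let $f$ be holomorphic on $V$. Suppose that for each $a\in\Gamma$ the function $F_a$ is holomorphic on $Q_a(\eta)$, is bounded by $1$, and equals $f$ on $V\cap Q_a(\eta)$. Then $f$ has a holomorphic extension $F$ to $\mathbb H^n$ with $|F|\lesssim1$, given by a formula linear in the $F_a$.*

*Proof. A smooth extension.* Choose cutoffs $\theta_a(z)=\prod_j\theta_{a,j}(z_j)$ that equal $1$ on $Q_a(\eta/4)$ and are supported, within $\mathbb H^n$, in $Q_a(\eta/2)$. Take each $\theta_{a,j}$ smooth, with values in $[0,1]$ and gradient $\lesssim1/r_j(a)$. Enumerate $\Gamma$, and put
$$\chi_b=\theta_b\prod_{c<b}(1-\theta_c),\qquad\Phi=\sum_b\chi_bF_b.$$
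The $\chi_b$ form a locally finite partition of unity. So $\Phi$ is smooth, $|\Phi|\le1$, and $\Phi=f$ on $V$.

Let $S\subseteq\{1,\dots,n\}$ be nonempty, and let $\mathbf a=(a_j)_{j\in S}\in\Gamma^S$. Expand $\big(\prod_{j\in S}\bar\partial_j\big)\chi_b$ by the product rule. Let $D_{\mathbf a}\chi_b$ be the term in which each $\bar\partial_j$ falls on the factor indexed by $a_j$, or zero if there is no such term.

The partial sums of the $\chi_b$ have the form $1-\prod_c(1-\theta_c)$, identically in the $\theta_c$. Near any given point, some $\theta_c$ is identically $1$. Consequently $\sum_bD_{\mathbf a}\chi_b=0$. Near that point,
$$\Psi_{\mathbf a}:=\frac1p\sum_b(D_{\mathbf a}\chi_b)F_b=\sum_b(D_{\mathbf a}\chi_b)\frac{F_b-F_c}{p},$$
so $\Psi_{\mathbf a}$ is smooth on $\mathbb H^n$. It is supported in $\bigcap_jQ_{a_j}(\eta/2)$.

If $\zeta\in Q_b(\eta/2)$, then $B_{\eta/4}(\zeta)\subseteq Q_b(\eta)$. So Lemma 2.1 and Proposition 4.1(iv) give
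$$|\Psi_{\mathbf a}(\zeta)|\lesssim M(\zeta)^{-1}\prod_{j\in S}r_j(a_j)^{-1}.\tag{5.2}$$
For $l\notin S$, let $(\mathbf a,a)$ denote $\mathbf a$ with the entry $a$ adjoined in position $l$. Let $(a)$ denote that entry alone. The product rule gives
$$\bar\partial_l\Psi_{\mathbf a}=\sum_a\Psi_{(\mathbf a,a)},\qquad\bar\partial_l\Phi=p\sum_a\Psi_{(a)}.\tag{5.3}$$

*The kernels.* Let $\zeta\in\bigcap_{j\in S}Q_{a_j}(3\eta/4)$ and $z\in\mathbb H^n$. Write $z^T$ for the point with coordinates $z_j$ for $j\in T$ and $\zeta_j$ otherwise. For $T\subseteq S$ put
$$g_T=\prod_{j\in T}\frac{k_{a_j}}{k_{a_j}(\zeta)}.$$
Define $W_U$ for $U\subseteq S$ recursively by $W_\emptyset=1$ and
$$\sum_{T\subseteq U}(-1)^{|T|}g_T(z^U)\,W_{U\setminus T}=0\qquad(U\ne\emptyset).\tag{5.4}$$
Then $W_U$ involves only the $a_j$ with $j\in U$. It is bounded and holomorphic in $(z,\zeta)$. We claim that
$$W_U=W_{U\setminus\{l\}}\quad\text{when }l\in U\text{ and }z_l=\zeta_l.\tag{5.5}$$

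This is clear if $U=\{l\}$. Otherwise let $U'=U\setminus\{l\}$, so that $z^U=z^{U'}$. The terms of (5.4) with $l\in T$ sum to zero, by (5.4) for $U'$. In the terms with $l\notin T$ and $T\ne\emptyset$, we may replace $W_{U\setminus T}$ by $W_{U'\setminus T}$, by induction. Comparing the result with (5.4) for $U'$ proves (5.5).

Write $W_{\mathbf a}=W_S$. Iterating (5.4) expresses it as a sum over ordered partitions $(T_1,\dots,T_m)$ of $S$:
$$W_{\mathbf a}=\sum\pm\prod_{h=1}^mg_{T_h}(z^{S_h}),\qquad S_h=T_h\cup\dots\cup T_m.\tag{5.6}$$
Now define
$$u_{\mathbf a}(z)=\int_{\mathbb H^S}\Psi_{\mathbf a}(\zeta)\,W_{\mathbf a}(z,\zeta)\prod_{j\in S}\frac{dA(\zeta_j)}{\pi(z_j-\zeta_j)},$$
where $\zeta_j=z_j$ for $j\notin S$. The extension will be
$$F=\Phi+\sum_{S\ne\emptyset}(-1)^{|S|}\sum_{\mathbf a\in\Gamma^S}p\,u_{\mathbf a}.\tag{5.7}$$

*The estimate.* We need an inequality in one variable. Let $\Sigma$ be a square of side at most $r$, and let $z\in\mathbb C$. Put $d\mu=dA(\zeta)/(r|z-\zeta|)$ on $\Sigma$. If $P$ is a polynomial of degree at most $d$ and $0\le\gamma\le1/(2d)$, then
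$$\int|P|^{-\gamma}\,d\mu\lesssim|P(z)|^{-\gamma}.\tag{5.8}$$
Indeed, with $\alpha$ running over the roots of $P$,
$$\left|\frac{P(z)}{P(\zeta)}\right|^\gamma\le\prod_\alpha\Big(1+\frac{|z-\zeta|}{|\zeta-\alpha|}\Big)^\gamma\le1+\sum_\alpha\frac{|z-\zeta|}{|\zeta-\alpha|},$$
and $\int_\Sigma|\zeta-\beta|^{-1}dA\lesssim r$ for every $\beta\in\mathbb C$.

Fix $z\notin V$, a set $S$, and one partition in (5.6). Let $\mu_{a,j}$ be the measure just described for the point $z_j$, with $r=r_j(a)$, restricted to the $j$th factor of $Q_a(\eta/2)$. On the support of $\Psi_{\mathbf a}$ we have $M(\zeta)\asymp M_{a_j}$ and $|k_{a_j}(\zeta)|\gtrsim1$ for all $j\in S$. For any $l\in T_1$, it follows that
$$M(\zeta)^{-1}\lesssim M(z)^{\epsilon|S|-1}\Big(1+\frac{M(z)}{M_{a_l}}\Big)\prod_{j\in S}M_{a_j}^{-\epsilon}.$$
Also $z^{S_1}=z$. By (5.2), the contribution of this partition to $\sum_{\mathbf a}|u_{\mathbf a}(z)|$ is therefore at most a constant times
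$$M(z)^{\epsilon|S|-1}\sum_{\mathbf a}\int\prod_{h=1}^m\prod_{j\in T_h}K_{a_j}(z^{S_h})\,d\mu_{a_j,j}(\zeta_j).\tag{5.9}$$

We integrate and sum over the indices in $T_m$, then over those in $T_{m-1}$, and so on. The point $z^{S_h}$ does not depend on the $\zeta_j$ with $j\in S_h$. We claim that, once $T_m,\dots,T_h$ have been treated, their factors contribute at most $C|p(z^{S_h})|^{-\epsilon|S_h|}$.

Assume this for $h+1$, where $S_{m+1}=\emptyset$. Apply (5.8) in each variable $\zeta_j$, $j\in T_h$. This replaces $|p(z^{S_{h+1}})|^{-\epsilon|S_{h+1}|}$ by $C|p(z^{S_h})|^{-\epsilon|S_{h+1}|}$, uniformly in the $a_j$. Then sum over $a_j$, $j\in T_h$, using Proposition 4.1(iii). This proves the claim.

So (5.9) is $\lesssim M(z)^{\epsilon|S|-1}|p(z)|^{-\epsilon|S|}$. Since $\epsilon|S|\le1/2$ and $|p(z)|\lesssim M(z)$, we conclude that
$$\sum_{S\neq\emptyset}\ \sum_{\mathbf a\in\Gamma^S}|p(z)u_{\mathbf a}(z)|\lesssim\Big(\frac{|p(z)|}{M(z)}\Big)^{1/2}\lesssim1.\tag{5.10}$$
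Thus (5.7) converges absolutely and boundedly off the null set $V$. In particular it converges as a distribution and may be rearranged.

*Holomorphy.* Fix $l$, and let $\mathbf a\in\Gamma^S$ with $l\notin S$. The Cauchy kernel is a fundamental solution of $\bar\partial$. So (5.5) gives, in the sense of distributions,
$$\bar\partial_lu_{(\mathbf a,a)}=\int_{\mathbb H^S}\Psi_{(\mathbf a,a)}\,W_{\mathbf a}\prod_{j\in S}\frac{dA(\zeta_j)}{\pi(z_j-\zeta_j)}.$$
For fixed $\mathbf a$, (5.2) and Proposition 4.1(iv) show that $\sum_a|\Psi_{(\mathbf a,a)}|\le C_{\mathbf a}/\operatorname{Im}z_l$. We may therefore sum over $a$ under the integral sign. By (5.3) and the holomorphy of $W_{\mathbf a}$, the sum is $\bar\partial_lu_{\mathbf a}$. Hence $\bar\partial_l$ annihilates
$$pu_{\mathbf a}-\sum_apu_{(\mathbf a,a)}.$$
In the same way it annihilates $\Phi-\sum_apu_{(a)}$. The series (5.7) is a signed sum of these expressions, so $\bar\partial_lF=0$.

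As this holds for every $l$, the function $F$ agrees almost everywhere with a bounded holomorphic function, which we again call $F$. By (5.10) and continuity, $|F-\Phi|\lesssim(|p|/M)^{1/2}$ everywhere. Hence $F=\Phi=f$ on $V$. ∎

It remains to assemble the results. We now drop the standing assumption on $p$.

*Proof of Theorem 1.8.* If no limit of $p$ is a saddle, Lemma 3.6(ii) and Proposition 5.1 give the operator $\mathcal E$.

Conversely, the functions with $\|f\|_{\rm loc}<\infty$ form a Banach space, since local extensions of the terms of an absolutely convergent series can be summed. If all these functions extend, the open mapping theorem gives the hypothesis of Proposition 2.3. So no limit is a saddle. ∎

*Proof of Theorem 1.6.* Lemma 3.6(iii) and Proposition 5.1 show that (d) implies (b), and (b) plainly implies (a).

Uniform limits of holomorphic functions on a variety are holomorphic [12], so $H^\infty(V)$ is a Banach space. By the open mapping theorem, (a) implies (c).

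Finally, assume (c). Every function in $\mathcal A$ is a uniform limit of polynomials in the disk coordinates. Montel's theorem therefore gives the hypothesis of Proposition 2.2. Since $\|F\|_V\le\|F|_V\|_{\rm loc}$, the hypothesis of Proposition 2.3 holds too. These two propositions give (d). ∎
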